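\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\DeclareMathOperator{\Br}{Br}

\title{The Poisson boundary of Thompson's groups and their subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{Poisson boundary} of a random walk on a group records all of its behaviour at infinity. We identify it for Thompson's groups $F$, $T$ and $V$ and for the Higman-Thompson groups, for every non-degenerate measure with finite first moment. For $F$ and $T$ it is the space of limit configurations of slope jumps. In particular, each of the two boundaries of $F$ constructed by Kaimanovich is the whole Poisson boundary. For finitely supported measures the method covers every subgroup of a Higman-Thompson group. As a consequence, the Liouville property of these subgroups does not depend on the generators and passes to subgroups.
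\end{abstract}

\section{Introduction}
Let $\mu$ be a probability measure on a finitely generated group $G$, and let $g_1,g_2,\ldots$ be independent with law $\mu$. The \emph{random walk} is the path $w_n=g_1\cdots g_n$, $w_0=1$. A \emph{boundary} is a measurable map $b$ from the space of paths to a standard Borel $G$-space which is invariant under the time shift and equivariant under left multiplication. It is \emph{maximal} if, up to null sets, it determines every shift-invariant event. In that case its target, equipped with the law of $b$, is the \emph{Poisson boundary} of $\mu$. If the Poisson boundary is a point, $\mu$ is called \emph{Liouville}. We call $\mu$ \emph{non-degenerate} if its support generates $G$ as a semigroup. It has \emph{finite first moment} if $\sum\mu(g)|g|<\infty$, where $|g|$ is the word length.

To construct a boundary is often much easier than to prove it maximal. For lamplighter groups over $\ZZ^k$, $k\geq3$, the limit configuration of lamps appears in the work of Kaimanovich and Vershik \cite{KV}. Its maximality was shown by Erschler \cite{Erschler} for $k\geq5$ and by Lyons and Peres \cite{LP} for $k\geq3$; see Frisch and Silva \cite{FS} for more general measures. A few subgroups of $V$ are covered by results of this kind, for example lamplighter groups over free groups \cite{KW} and the lampshuffler group over $\ZZ$ \cite{Silva}.

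For non-degenerate finitely supported measures on $F$, Kaimanovich \cite{KaiF} constructed two non-trivial boundaries. The first is the limit of the jumps of the slope of $w_n$ at the dyadic points. The second assigns to each dyadic point $x$ the end of the Schreier graph to which $xw_n$ converges. Related non-triviality results are due to Mishchenko \cite{Mish} and Stankov \cite{Stankov}. For $T$, Gilabert Vio, Kravaris and Silva \cite{GKS} showed that the circle is not maximal, answering a question of Deroin and Navas; they also use the boundary formed by the jumps. These works leave the Poisson boundary itself undetermined, and we know of no earlier identification for a non-degenerate finitely supported measure on $F$, $T$ or $V$. In Section~\ref{jumps} we prove:

\begin{theorem}\label{jumpthm}
Let $\mu$ be any measure with finite first moment on $F$ or on $T$. Then the limit jump configuration is a maximal boundary.
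\end{theorem}

\begin{corollary}\label{kaicor}
For a non-degenerate finitely supported measure on $F$, each of Kaimanovich's two boundaries is the Poisson boundary.
\end{corollary}

Elements of the Higman-Thompson groups $G_{d,r}$, among them $V=G_{2,1}$, need not preserve any order. For these groups we replace the jumps by the \emph{limit forest}, which is defined in Section~\ref{defs}. In Section~\ref{higman} we obtain:

\begin{theorem}\label{forestthm}
Let $\mu$ be a measure with finite first moment on $G_{d,r}$. The limit forest is a maximal boundary in each of the following cases:
\begin{enumerate}
\item[(a)] $\mu$ is finitely supported;
\item[(b)] $\mu$ is non-degenerate;
\item[(c)] $G_{d,r}=V$ and $\mu$ is supported in $T$.
\end{enumerate}
\end{theorem}

In case (a) the support may generate any subgroup. Thus the theorem applies to the Houghton groups, and to the many other groups with context-free co-word problem which are embedded in $V$ in \cite{BDPR}. It is a long-standing question whether the Liouville property of simple random walk on a group depends on the generators, and whether it passes to subgroups. For our groups we can answer both parts.

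\begin{corollary}\label{liouville}
Let $\mu$ and $\nu$ be symmetric finitely supported measures on $G_{d,r}$, with $\nu$ supported in the group generated by the support of $\mu$. If $\mu$ is Liouville, then so is $\nu$.
\end{corollary}

The method comes from Lehnert and Schweitzer's proof \cite{LS} that $G_{d,r}$ has context-free co-word problem. They follow a single prefix on a pushdown stack while a word acts letter by letter. A suitably chosen prefix becomes short at some moment, and a cyclic permutation moves this moment to the start of the word, so that finitely many starting points suffice. We do the same along a random word, with the time shift in place of the cyclic permutation. This shows in Section~\ref{top} that only a sublinear part of the tree diagram of $w_n$ is altered later. Their automaton gives the sharper estimate needed in case (a).

The other ingredient is Kaimanovich's entropy criterion \cite{Kai}. The plan of recovering $w_n$ from a limit configuration and a short list of corrections is the one used for lamplighters in \cite{Erschler,LP,FS}. In Section~\ref{limits} we prove Corollary~\ref{liouville} and discuss the hypotheses. Groups of homeomorphisms act on the right, and $C$ denotes constants which depend only on the group, its generators and $\mu$.

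\section{Definition of limit forests and jump configurations}\label{defs}
Let $Q$ and $\Sigma$ be alphabets with $r\geq1$ and $d\geq2$ letters. Put $\Omega=Q\Sigma^\NN$ and $W=Q\Sigma^*$. The elements $u\in W$ are called \emph{addresses}, and $u\Sigma^\NN$ is the \emph{cone} of $u$. By a prefix of an address we always mean a prefix in $W$. A \emph{barrier} is a finite set of addresses whose cones partition $\Omega$. The group $G=G_{d,r}$ consists of the homeomorphisms of $\Omega$ which replace prefixes according to a bijection between two barriers. It is finitely generated \cite{Higman}.

If $D\subset W$ is finite and closed under prefixes, let $\partial D$ be the set of addresses outside $D$ all of whose proper prefixes lie in $D$. This is a barrier with $r+(d-1)|D|$ elements.

\begin{definition}
A \emph{chart} is a map $\Sigma^\NN\to\Omega$ of the form $\omega\mapsto(u\omega)g$ with $u\in W$ and $g\in G$. The \emph{children} of a chart $\phi$ are the $d$ charts $\omega\mapsto\phi(\sigma\omega)$, $\sigma\in\Sigma$.
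\end{definition}

The charts form a countable set $X$, on which $G$ acts from the right, taking children to children. We identify the address $u$ with the chart $\omega\mapsto u\omega$, so that $W\subset X$. We say that $g$ \emph{carries} the address $u$ if $ug\in W$, that is, if $g$ acts on the cone of $u$ by a single prefix replacement. Otherwise $g$ \emph{breaks} $u$.

The set $\Br(g)$ of addresses broken by $g$ is finite and closed under prefixes. An address broken by $gh$ is either broken by $g$ or carried by $g$ into $\Br(h)$. Hence $|\Br(g)|\leq C|g|$. Moreover
\begin{equation}\label{diagram}
(\partial\Br(g))\,g=\partial\Br(g^{-1}).
\end{equation}
Indeed, if $u$ and $ug$ are addresses, then $g$ carries the parent of $u$ exactly when $g^{-1}$ carries the parent of $ug$. Equation~\eqref{diagram} is the reduced tree diagram of $g$. The almost invariant set $W\subset X$ is essentially the one which Farley used to construct proper actions on Hilbert space \cite{Farley}.

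\begin{definition}
The \emph{limit forest} of a path $(w_n)$ is
\[L=\{\phi\in X\mid \phi w_n\in W\text{ for all sufficiently large }n\}.\]
\end{definition}

The path $(gw_n)$ has limit forest $Lg^{-1}$, so $L$ is a boundary. Every finite subset of $L$ is mapped into $W$ by some $w_n$. Therefore distinct elements of $L$ have no common child.

Now let $d=2$ and $r=1$. We omit the letter from $Q$, so addresses are binary words. An address $u$ of length $\ell(u)$ corresponds to a dyadic interval $I(u)\subset[0,1]$ of length $2^{-\ell(u)}$. The subgroups $F\leq T\leq V$ act by piecewise linear homeomorphisms on $[0,1]$ and on $\RR/\ZZ$ respectively \cite{CFP}. An element of $T$ carries $u$ to $u'$ exactly when it maps $I(u)$ affinely onto $I(u')$. The \emph{jump} of $g$ at a dyadic point $x$ is
\[j_g(x)=\log_2 g'(x+)-\log_2 g'(x-)\in\ZZ.\]
The chain rule gives $j_{gh}(x)=j_g(x)+j_h(xg)$, and hence $\sum_x|j_g(x)|\leq C|g|$.

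\begin{definition}
The \emph{limit jump configuration} $c$ of a path is given by $c(x)=\lim_n j_{w_n}(x)$ if this sequence is eventually constant, and by $c(x)=*$ otherwise.
\end{definition}

By the chain rule $c$ is a boundary. The symbol $*$ allows us to dispense with any transience assumption. For the measures of Corollary~\ref{kaicor} it almost surely does not occur \cite{KaiF}.

For $F$ we use only the dyadic points of $(0,1)$. This group has a second model, which is the one in \cite{KaiF}. Identify $(0,1)$ with $\RR$ by mapping $I(0^k1)$ and $I(1^k0)$ affinely onto $[-k,-k+1]$ and $[k-1,k]$, for $k\geq1$. Elements of $F$ become piecewise linear maps of $\RR$ which are integer translations near $\pm\infty$, and jumps can be measured in this coordinate. If $g\in F$ carries $u$, then $g$ is affine on $I(u)$ in this model too. For $u=0^k$ or $1^k$ it is a translation there. For all other $u$ the change of coordinates is affine on both $I(u)$ and $I(ug)$. We prove Theorem~\ref{jumpthm} for both models.

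\section{The top tree has sublinear size}\label{top}
From now on $\mu$ has finite first moment, and therefore finite entropy. For a boundary $b$ put $p_n^b(g)=\PP(w_n=g\mid b)$. Kaimanovich \cite[Section 4]{Kai} proved that, for a measure of finite entropy, $-\frac1n\log p_n^b(w_n)$ converges almost surely to a constant $h\geq0$, and that $b$ is maximal if and only if $h=0$. We use the following known consequence; compare \cite{LP}.

\begin{lemma}\label{criterion}
Let $E_n$ be events with $\limsup\PP(E_n)>0$, and let $N_n=e^{o(n)}$. Suppose that, for each value of $b$, the paths in $E_n$ with this value have at most $N_n$ different positions at time $n$. Then $b$ is maximal.
\end{lemma}
\begin{proof}
If $h>0$, then $\PP(E_n)\leq\PP(p_n^b(w_n)>e^{-hn/2})+N_ne^{-hn/2}\to0$.
\end{proof}

The next lemma plays the part which cyclic permutations play in \cite{LS}.

\begin{lemma}\label{shift}
Let $Y$ be a countable set and let $f:G\times Y\to[0,\infty)$ satisfy $\sum_yf(g,y)\leq C|g|$. Let $\tau(y;g_1,g_2,\ldots)\in\{0,1,\ldots,\infty\}$ be measurable. Then
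\[\EE\sum_{t=1}^n\sum_{y\in Y}f(g_t,y)\,\mathbf 1\{n-t<\tau(y;g_t,g_{t+1},\ldots)<\infty\}=o(n).\]
\end{lemma}
\begin{proof}
Shift time $t$ to time $1$. The expectation becomes $\sum_{m<n}a_m$, where
\[a_m=\EE\sum_yf(g_1,y)\,\mathbf 1\{m<\tau(y;g_1,g_2,\ldots)<\infty\}.\]
By dominated convergence $a_m\to0$.
\end{proof}

Let $A(g)\subset X$ consist of $\Br(g)$, the children of its elements, and $\Br(g^{-1})g^{-1}$. Then $|A(g)|\leq C|g|$. We say that a chart $\phi$ is \emph{touched} at time $t$ if $\phi w_{t-1}\in A(g_t)$. This is the case whenever exactly one of $\phi w_{t-1}$ and $\phi w_t$ is an address. Let $R_n$ be the number of charts which are touched both at a time $\leq n$ and at a time $>n$. Finally put
\begin{gather*}
D_n=\Br(w_n),\qquad P_n=\bigcup_{m>n}\Br(g_{n+1}\cdots g_m),\\
\Theta_n=\Br(w_n^{-1})\cap P_n.
\end{gather*}
These three sets are closed under prefixes. We call $\Theta_n$ the \emph{top tree}. An address $u$ is \emph{old} if $uw_n^{-1}\in W$, and \emph{settled} if $u\notin P_n$. Every $u\in\partial\Theta_n$ is old or settled, possibly both. If it is old, then $uw_n^{-1}\in\partial D_n$ by~\eqref{diagram}. If it is settled, then $uw_n^{-1}\in L$.

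\begin{lemma}\label{small}
We have $\EE R_n=o(n)$, $|\Theta_n|\leq R_n$ and
\[|D_n\cap L|+|\partial D_n\setminus L|\leq R_n+r.\]
\end{lemma}
\begin{proof}
For a chart counted by $R_n$, let $t\leq n$ be the last time up to $n$ at which it is touched. The waiting time until it is touched again is finite and exceeds $n-t$. So the first claim follows from Lemma~\ref{shift}, with $Y=X$, with $f(g,\cdot)$ the indicator function of $A(g)$, and with
\[\tau(y;g_1,g_2,\ldots)=\inf\{i\geq1\mid yg_1\cdots g_i\in A(g_{i+1})\}.\]

If $u\in\Theta_n$ and $\phi=uw_n^{-1}$, then $\phi w_m$ lies outside $W$ for $m=0$, inside for $m=n$, and outside for some $m>n$. So $\phi$ is counted by $R_n$. The same holds for $\phi\in D_n\cap L$, with inside and outside exchanged.

Let $u\in\partial D_n\setminus L$ with $u\notin Q$. Then $uw_n\in W$, but $uw_m\notin W$ for some $m>n$, so $u$ is touched after time $n$. Its parent $p$ lies in $D_n$. At the first time $t\leq n$ with $pw_t\notin W$ we have $pw_{t-1}\in\Br(g_t)$, so $u$ is touched at time $t$.
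\end{proof}

By Markov's inequality and the law of large numbers, there are integers $k_n=o(n)$ such that the events
\[E_n=\{R_n\leq k_n\text{ and }|w_n|\leq Cn\}\]
have probability tending to $1$. All our counting rests on the fact that a set with $O(n)$ elements has $e^{o(n)}$ subsets of size $O(k_n)$. For trees we use it in the following form.

\begin{lemma}\label{count}
Let $S\subset W$. There are at most $\sum_{i\leq k}\binom mi$ finite prefix-closed sets $D$ such that $D\cup\partial D$ has at most $m$ elements, of which at most $k$ lie in the symmetric difference $D\triangle S$.
\end{lemma}
\begin{proof}
List $D\cup\partial D$ by length and then lexicographically. Once we know which of the first $i$ entries belong to $D$, we know the next entry, or that there is none. Hence $D$ is determined by $S$ and by the positions in the list of the entries from $D\triangle S$.
\end{proof}

Taking $S=\emptyset$, we see that $\Theta_n$ takes only $e^{o(n)}$ values on $E_n$.

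\section{Jump configurations are maximal}\label{jumps}
We begin with $F$, where the argument is shortest. The proof for $T$ needs one further step.

\begin{proof}[Proof of Theorem~\ref{jumpthm} for $F$]
Fix one of the two models and a value of $c$. For a path in $E_n$ put $f=w_n^{-1}$, and record:
\begin{enumerate}
\item the tree $\Theta_n$, and which elements of $\partial\Theta_n$ are old;
\item the jumps of $f$ at the common endpoints of the intervals $I(u)$, $u\in\partial\Theta_n$;
\item the germ of $f$ at the left end of the interval or line.
\end{enumerate}

\textbf{Step 1:} There are $e^{o(n)}$ possible records.

\noindent For the first item this follows from Section~\ref{top}. The second is a list of at most $k_n+1$ integers whose absolute values have sum $O(n)$. The third is a single integer of size $O(n)$.

\textbf{Step 2:} The record and $c$ determine $f$.

\noindent We go through the intervals $I(u)$, $u\in\partial\Theta_n$, from left to right. The germ of $f|_{I(u)}$ at the left end of $I(u)$ is known: for the first interval by item 3, and for the others by the preceding interval and item 2. If $u$ is old, then $f$ is affine on $I(u)$, and so it is determined there.

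Otherwise $u$ is settled. Then every $g_{n+1}\cdots g_m$ is affine on $I(u)$. For each dyadic point $y$ in the interior of $I(u)$ the chain rule gives $c(yf)=j_{w_n}(yf)$, that is,
\begin{equation}\label{ode}
j_f(y)=-c(yf).
\end{equation}
Two elements of the group which have the same germ at the left end of $I(u)$ and satisfy~\eqref{ode} agree on $I(u)$. For if they agree up to an interior point $y$, they have the same value and the same left slope at $y$, and hence the same right slope.

Lemma~\ref{criterion} now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jumpthm} for $T$]
If the support of $\mu$ generates a finite group, Lemma~\ref{criterion} applies at once. Otherwise it generates an infinite semigroup. Almost surely every word in the support occurs as a block of increments, so the path visits infinitely many elements.

On this event some $u_0\in\partial\Theta_n$ is not settled, because only finitely many elements $g$ satisfy $\Br(g)\subset\Theta_n$. Take the first such $u_0$. It is old, and we put $v_0=u_0w_n^{-1}\in\partial D_n$. The pair $(u_0,v_0)$ determines $f=w_n^{-1}$ on $I(u_0)$. We record it in place of item 3. Step 2 above, carried out once around the circle, then recovers $f$. It remains to show that, given $c$, there are only $e^{o(n)}$ possibilities for $v_0$ on an event of probability tending to $1$.

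\textbf{Step 1:} The sum $Z_n=\sum_{x:\,c(x)=0}|j_{w_n}(x)|$ has expectation $o(n)$.

\noindent We have $|j_{w_n}(x)|\leq\sum_{t\leq n}|j_{g_t}(xw_{t-1})|$. If $c(x)=0$ and $j_{w_n}(x)\neq0$, then there is a last time at which the jump at $x$ changes, and it is later than $n$. So we can apply Lemma~\ref{shift} with the weights $|j_g(y)|$ and with
\[\tau(y;g_1,g_2,\ldots)=\sup\{i\geq0\mid j_{g_{i+1}}(yg_1\cdots g_i)\neq0\},\qquad\sup\emptyset=0.\]
After enlarging $k_n=o(n)$, we may add to the definition of $E_n$ that $Z_n\leq k_n$ and that the path visits infinitely many elements.

\textbf{Step 2:} Given $c$, the address $v_0$ takes $e^{o(n)}$ values on $E_n$.

\noindent Let $S$ be the set of addresses $v$ for which the interior of $I(v)$ contains a point $x$ with $c(x)\neq0$, the value $*$ included. It is determined by $c$ and closed under prefixes. It is disjoint from $L$, since for an address $v\in L$ the map $w_m$ is affine on $I(v)$ for all large $m$.

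Put $D=S\cap D_n$. An element of $D\cup\partial D$ which lies in $D\triangle S$ belongs to $S\cap\partial D_n\subset\partial D_n\setminus L$. By Lemmas~\ref{small} and~\ref{count} there are $e^{o(n)}$ possibilities for $D$. Since $v_0\notin D$, it has a prefix $v_1\in\partial D$. As $|\partial D|=O(n)$, there are $e^{o(n)}$ possibilities for $v_1$.

Suppose $v_1\neq v_0$. Then $v_1\in D_n$, so $v_1\notin S$, and $c$ vanishes in the interior of $I(v_1)$. Therefore $\log_2w_n'$ varies by at most $Z_n$ on $I(v_1)$. On $I(v_0)$ it equals $\ell(v_0)-\ell(u_0)$. Somewhere on $I(v_1)$ it is at most $\ell(v_1)$, because the image of $I(v_1)$ has length at most $1$. Hence
\[\ell(v_0)-\ell(v_1)\leq\ell(u_0)+Z_n\leq|\Theta_n|+Z_n\leq2k_n.\]
So each $v_1$ leaves at most $2^{2k_n+1}$ possibilities for $v_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kaicor}]
The first boundary is $c$ in the line model. For the second it suffices to show that it determines $c$ in the interval model.

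By \cite{KaiF}, almost surely $yw_n$ leaves every finite set and converges to an end of the Schreier graph, for every dyadic $y\in(0,1)$. Write dyadic points as finite binary expansions ending in $1$. For fixed $k$, a generator changes the last $k$ digits of only finitely many points. So the limit end of $yw_n$ determines the last $k$ digits of $yw_n$ for large $n$.

Fix $x$ and write $xw_n=0.u_n1$. Since $\ell(u_n)\to\infty$ and the support is finite, there is $n_0$ such that $g_{n+1}$ carries $u_n$ to $u_{n+1}$ for all $n\geq n_0$. Hence for every sufficiently large $i$ there are $p,q\geq1$ such that
\[(x+2^{-i})w_n=0.u_n10^p1,\qquad(x-2^{-i})w_n=0.u_n01^q1\]
for all $n\geq n_0$. Comparing the two slopes at $x$ gives $c(x)=q-p$. The numbers $p$ and $q$ can be read from the limit ends of the points $x\pm2^{-i}$, and we obtain $c(x)$ by letting $i\to\infty$.
\end{proof}

\section{Limit forests in the groups $G_{d,r}$}\label{higman}
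Without an order we cannot pass from one cone to the next. Instead we recover the charts $uw_n^{-1}$, $u\in\partial\Theta_n$, as a set, and count their arrangements separately. This requires better bounds for the top tree. For an address $v$ let $\tau_v=\inf\{m\mid vw_m\notin W\}$.

The first bound uses the automaton of \cite{LS}. Polynomial tail estimates for probabilistic pushdown automata are known \cite{BKKV}; we include a short proof of the one we need.

\begin{lemma}\label{finite}
If $\mu$ is finitely supported, then $\EE|\Theta_n|=O(n^{1-\gamma})$ for some $\gamma\in(0,1)$.
\end{lemma}
\begin{proof}
Let $S$ be the support of $\mu$ and fix an address $v$.

\textbf{Step 1:} The function $\Phi(z)=\sum_m\PP(\tau_v=m)z^m$ is semialgebraic on $[0,1]$.

\noindent Let $\Lambda\subset S^*$ be the language of words which break $v$, while none of their proper prefixes does. Choose $k$ such that every $s\in S$ carries every address with at least $k$ letters. Consider a pushdown automaton with access to the $k$ top cells, which starts with $v$ on its stack, the first letter on top. On reading $s$, it can see whether $s$ carries the current address. If so, it performs the prefix replacement. If not, it accepts, and rejects any further input. This automaton is deterministic and recognizes $\Lambda$. So $\Lambda$ has an unambiguous context-free grammar. We may assume that $\Lambda\neq\emptyset$ and that the grammar has no useless variables.

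Give the letter $s$ the weight $\mu(s)z$, and for each variable sum the weights of its derivation trees. These sums form the least non-negative solution of the finite polynomial system given by the productions. By unambiguity the sum for the start variable is $\Phi(z)$. The other sums are finite for $z\leq1$, because $\Phi(1)\leq1$ and every variable occurs in a derivation. The least non-negative solution is definable by a first-order formula over $\RR$, so $\Phi$ is semialgebraic by the Tarski-Seidenberg theorem.

\textbf{Step 2:} $\PP(m<\tau_v<\infty)=O(m^{-\gamma})$ for some $\gamma\in(0,1)$.

\noindent The function $\Phi$ is continuous on $[0,1]$. A continuous semialgebraic function on a compact interval is H\"older continuous, by the \L ojasiewicz inequality \cite[Section 2.6]{BCR}. Hence
\[(1-e^{-1})\,\PP(m<\tau_v<\infty)\leq\Phi(1)-\Phi(1-1/m)=O(m^{-\gamma}).\]

\textbf{Step 3:} Finitely many $v$ suffice.

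\noindent Put $K=\bigcup_{s\in S}\Br(s^{-1})$. Let $u\in\Theta_n$ and $\phi=uw_n^{-1}$, and let $t\leq n$ be the last time with $\phi w_{t-1}\notin W$. Then $v=\phi w_t$ lies in $K$, and the pair $(t,v)$ determines $u$. The increments $g_{t+1},g_{t+2},\ldots$ first break $v$ after a number of steps which is finite and exceeds $n-t$. Therefore
\[\EE|\Theta_n|\leq\sum_{v\in K}\sum_{m<n}\PP(m<\tau_v<\infty)=O(n^{1-\gamma}),\]
where $\gamma$ is the least of the exponents for $v\in K$.
\end{proof}

\begin{lemma}\label{nondeg}
If $\mu$ is non-degenerate, then $\inf_n\PP(|\Theta_n|\leq k)>0$ for some $k$.
\end{lemma}
\begin{proof}
We use the standard fact that every proper clopen subset of $\Omega$ can be mapped into any given cone by an element of $G$. In particular, $G$ preserves no probability measure on $\Omega$.

\textbf{Step 1:} There is an address $v$ with $\PP(\tau_v=\infty)>0$.

\noindent Let $M$ be the operator $(M\xi)(\phi)=\sum_g\mu(g)\xi(\phi g)$ on $\ell^2(X)$. Suppose that $(1+M)/2$ has norm $1$. Then there are unit vectors $\xi_i$ which are asymptotically invariant under each element of the support, and so under each element of $G$. Push the measures $|\xi_i|^2$ to $\Omega$ by evaluating charts at a fixed sequence. A weak limit point is an invariant probability measure, which is impossible. Hence
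\[\sum_{m\geq0}M^m=\frac12\sum_{m\geq0}\Bigl(\frac{1+M}2\Bigr)^m,\]
an identity of non-negative kernels, defines a bounded operator.

The function $q(\phi)=\mu\{g\mid\phi\in\Br(g)\}$ lies in $\ell^1(X)\subset\ell^2(X)$, by the moment assumption. We have $\PP(\tau_v<\infty)\leq\sum_m(M^mq)(v)$. The right side is square-summable in $v$, so it is less than $1$ for some $v\in W$.

\textbf{Step 2:} The past and the future can be kept apart.

\noindent Split $Q\Sigma$ into two non-empty sets $B$ and $B'$. Some product $s_1\cdots s_m$ of elements of the support maps $B\Sigma^\NN$ into the cone of $v$. With positive probability the walk begins with $s_1,\ldots,s_m$ and $v\notin P_m$. Then no sufficiently long address in $B\Sigma^*$ is ever broken. So there are $k'$ and $p>0$ with
\[\PP(|P_n\cap B\Sigma^*|\leq k')=\PP(|P_0\cap B\Sigma^*|\leq k')\geq p.\]
The element $w_n^{-1}$ has the law of the $n$th position of the walk driven by $g\mapsto\mu(g^{-1})$. We apply the same argument to this measure and to $B'$. After adjusting $k'$ and $p$, we get
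\[\PP(|\Br(w_n^{-1})\cap B'\Sigma^*|\leq k')\geq p\qquad\text{for all }n.\]
The two events are independent, and together they imply $|\Theta_n|\leq r+2k'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{forestthm}]
Fix a value of $L$, and consider the paths in $E_n$ with this limit forest. Put $U_n=(\partial\Theta_n)w_n^{-1}\subset X$. The element $w_n$ is determined by $\Theta_n$, the set $U_n$, and the bijection $u\mapsto uw_n^{-1}$ from $\partial\Theta_n$ to $U_n$. We already know that there are $e^{o(n)}$ possibilities for $\Theta_n$.

\textbf{Step 1:} There are $e^{o(n)}$ possibilities for $U_n$.

\noindent By Lemma~\ref{small} and by Lemma~\ref{count} with $S=W\setminus L$, there are $e^{o(n)}$ possibilities for $D_n$. Fix one. Starting with $\partial D_n$, repeatedly add a chart of $L$ all of whose children are already present. Distinct charts of $L$ have no common child, so after $i$ additions we have $di\leq|\partial D_n|+i$. The process therefore stops. The resulting set $N$ depends only on $L$ and $D_n$, and $|N|\leq2|\partial D_n|=O(n)$.

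We claim that $U_n\subset N$. If $u\in\partial\Theta_n$ is old, then $uw_n^{-1}\in\partial D_n$. Otherwise $u$ is settled and lies in $\Br(w_n^{-1})$. Every extension $u'$ of $u$ is then settled, so $u'w_n^{-1}\in L$. For $u'\in\partial\Br(w_n^{-1})$ this chart lies in $\partial D_n$, by~\eqref{diagram}. Induction from these leaves up to $u$ gives $uw_n^{-1}\in N$.

Thus $U_n$ is a subset of $N$ with at most $r+(d-1)k_n$ elements.

\textbf{Step 2:} There are $e^{o(n)}$ possibilities for the bijection, on an event whose probability stays away from $0$.

\noindent In case (a), Lemma~\ref{finite} shows that $|\Theta_n|\leq n^{1-\gamma/2}$ with probability tending to $1$, and then $|\partial\Theta_n|!=e^{o(n)}$. In case (b), we intersect $E_n$ with the event of Lemma~\ref{nondeg}, on which the number of bijections is bounded. In case (c) the bijection respects the cyclic order of the images of the charts, so there are at most $|\partial\Theta_n|$ possibilities.

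In each case Lemma~\ref{criterion} shows that $L$ is maximal.
\end{proof}

\section{How far the method goes}\label{limits}
Theorem~\ref{forestthm} turns the Liouville property into a question about one chart at a time. For symmetric measures this is a question about electrical networks.

\begin{proof}[Proof of Corollary~\ref{liouville}]
Let $\Gamma_\mu$ be the network on $X$ in which $\phi$ and $\phi s$ are joined by an edge of conductance $\mu(s)$. Only finitely many edges join $W$ to $X\setminus W$. As $X$ is countable, Theorem~\ref{forestthm}(a) shows that $\mu$ is not Liouville if and only if $0<\PP(\phi\in L)<1$ for some $\phi$.

In a recurrent component the walk visits every vertex infinitely often, so this probability is $0$ or $1$. In a transient component the walk eventually stays in $W$ or in $X\setminus W$. Since the cut is finite, it ends on a given side with positive probability exactly when that side of the component contains a transient connected subnetwork. So $\mu$ is not Liouville if and only if some component of $\Gamma_\mu$ contains two transient connected subnetworks, one in $W$ and one in $X\setminus W$.

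Suppose that $\Gamma_\nu$ contains such a pair. Writing each element of the support of $\nu$ as a word in the support of $\mu$ replaces the edges of $\Gamma_\nu$ by paths of bounded length in $\Gamma_\mu$. Each edge of $\Gamma_\mu$ is used boundedly often, so only finitely many of these paths cross the cut. Delete the corresponding edges from the two subnetworks. Each retains a transient component, and transience is preserved when edges are replaced by paths of bounded length and bounded overlap \cite[Section 2.6]{LPbook}. This gives such a pair in a component of $\Gamma_\mu$.
\end{proof}

The moment assumption in Theorem~\ref{forestthm} cannot be replaced by finite entropy. Let $S$ be a finite symmetric generating set of $T$ or of $V$, and enumerate the charts. Choose $h_1,h_2,\ldots\in T$ inductively, so that $h_k$ breaks every address of the form $\phi w$, where $\phi$ is one of the first $k$ charts and $w$ is a product of at most $4^k$ elements of $S\cup\{h_1,\ldots,h_{k-1}\}$. This is possible because there are only finitely many such addresses. Distribute mass $1/2$ evenly on $S$, and give $h_k$ the mass $2^{-k-1}$.

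This measure has finite entropy. Almost surely, $h_k$ occurs by time $4^k$ for all large $k$, and for infinitely many $k$ it occurs before every $h_i$ with $i>k$. So every chart lies outside $W$ infinitely often, and $L=\emptyset$. But the group is not amenable, so the Poisson boundary is not trivial \cite{KV}.

One case with finite first moment remains open: an infinitely supported degenerate measure on $G_{d,r}$ which does not fall under (c). Our proof applies to it whenever $|\Theta_n|\log(2+|\Theta_n|)/n\to0$ in probability, whereas Lemma~\ref{small} gives only $|\Theta_n|/n\to0$. We do not know whether the limit forest is always maximal for such measures.

\end{document}
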